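# The isoperimetric profile of every vertex-transitive graph is almost monotone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether the isoperimetric profile $I$ of an infinite finitely generated group is bounded by a constant multiple of its greatest nondecreasing minorant $I_\uparrow$. We prove that $I(n)\le 163\,I_\uparrow(n)$ for every $n$ on every infinite, connected, locally finite vertex-transitive graph. Unless the graph is two-ended, we also prove that $I(n)/I_\uparrow(n)\to1$. For two-ended graphs the optimal constant is $3/2$. In all cases the vertices can be enumerated so that the first $n$ of them have boundary at most $654\,I_\uparrow(n)$.

## 1. Introduction

Throughout, $X$ is an infinite connected vertex-transitive simple graph with vertex set $V$ and finite degree $\Delta$. For $F\subset V$, let $\partial F$ be the set of vertices outside $F$ adjacent to $F$, and let $B(F)$ be the number of edges leaving $F$. Put
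$$
I(n)=\min_{|F|=n}|\partial F|,\qquad I_\uparrow(n)=\min_{m\ge n}I(m),\qquad j(n)=\max_{0<|F|\le n}\frac{|F|}{B(F)}.
$$
Define $I_E$ and $I_{E,\uparrow}$ like $I$ and $I_\uparrow$, using $B(F)$ in place of $|\partial F|$.

Gromov [G, p. 501] asked whether $I/I_\uparrow$ is bounded on every Cayley graph of an infinite finitely generated group.

### Previous results

Mukherjee [M1] proved, for every $X$, that
$$
I_E(n)\le\Delta\sum_{k:\,2^k\le n}I_{E,\uparrow}(\lfloor n/2^k\rfloor),\qquad j(v)\le\Delta\,\frac vu\,j(u)\quad(u\le v).
$$
The resulting bound on $I/I_\uparrow$ is $O(\log n)$, and he obtained $O(\log\log n)$ for groups of exponential growth.

He also answered Gromov's question, and constructed nested exhaustions with boundary $O(I_\uparrow(n))$, for several classes of groups. These include elementary amenable groups, branch groups, products of infinite groups, wreath products, and groups with a Schreier graph satisfying a condition on rays. The constants in general depend on the group and its generators, and the question remained open for general amenable groups.

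In [M2] he found the asymptotics of both profiles on Cayley graphs of polynomial growth of degree at least two. These give $I/I_\uparrow\to1$ for that class, with a power rate.

### New results

**Theorem A.** *The following hold for every $X$.*

1. *Every finite $A\subset V$ has an ordering whose initial segments $P$ all satisfy $|\partial P|\le163\,|\partial A|$. Consequently, for all $n\ge1$,*
$$I(n)\le163\,I_\uparrow(n),\qquad I_E(n)\le163\,\Delta\,I_{E,\uparrow}(n).$$
2. *If $X$ is two-ended, $163$ can be replaced by $3/2$.*
3. *There is an enumeration $V=\{x_1,x_2,\dots\}$ with $|\partial\{x_1,\dots,x_n\}|\le654\,I_\uparrow(n)$ for all $n\ge1$.*

This answers Gromov's question, with a constant independent of the group and the generating set. The next theorem gives the sharp asymptotic constant. It applies to every finitely generated group that is not virtually cyclic.

**Theorem B.** *Suppose $X$ is not two-ended. Then*
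$$\lim_{n\to\infty}\frac{I(n)}{I_\uparrow(n)}=\lim_{n\to\infty}\frac{I_E(n)}{I_{E,\uparrow}(n)}=1.$$
*Moreover, let $b(F)$ denote either $|\partial F|$ or $B(F)$. For every $\delta>0$ there is $\eta=\eta(\delta,\Delta)>0$ such that every finite $A$ with $b(A)\le\eta|A|$ has an ordering whose initial segments satisfy $b(P)\le(1+\delta)b(A)$.*

We also improve the two-scale inequality of [M1] by a power. Put $\alpha=\log3/\log4<4/5$.

**Theorem C.** *If $X$ is not two-ended, then for all integers $1\le u\le v$,*
$$
j(v)\le257\,\Delta\Big(\frac vu\Big)^{\alpha}j(u),\qquad I_E(u)\le10^5\Delta^2\Big(\frac uv\Big)^{1-\alpha}I_E(v).
$$
*If $X$ does not have polynomial growth, $\alpha$ can be replaced by any $\theta\in(0,1)$, with $257$ and $10^5$ replaced by constants depending only on $\theta$.*

The last sentence of Theorem C uses a theorem of Tessera and Tointon. Everything else needs only standard facts about Haar measure and ends.

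### Sharpness

Generate $\mathbb Z\times\mathbb Z/q$ by the nonzero elements of $\{-1,0,1\}\times\mathbb Z/q$; the case $q=2$ appears in [M1]. The closed neighbourhood of a set meeting $k$ columns contains at least $k+2$ full columns, with equality for consecutive columns. So $I(n)=q(\lceil n/q\rceil+2)-n$. Thus $I_\uparrow\equiv2q$, while $I(kq+1)=3q-1$. The constant $3/2$ is therefore optimal, and two-ended graphs must be excluded from Theorem B.

The edge constant must grow linearly with $\Delta$. On the Cartesian product $K_{2q}\,\square\,\mathbb Z$ we have $\Delta=2q+1$, $I_E(q)\ge q(q+2)$ and $I_{E,\uparrow}(q)\le4q$.

We do not determine the best universal constant in Theorem A(1). It lies between $3/2$ and $163$.

### Method

A finite set $A$ defines an invariant pseudometric, which measures how many translates of $A$ separate two points. This is the quantity behind the Coulhon–Saloff-Coste inequality [CS]. We join points that are close in this pseudometric, and apply a growth estimate to the resulting graph rather than to $X$. The estimate is the tripod packing argument of Benjamini, Finucane and Tessera [BFT]. It shows that translates of $A$ cut smaller sets at a cost that is summable over scales.

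The use of recursive cuts to build orderings, and of disjoint translates to build exhaustions, follows [M1, §5]. That paper credits the former to Freedman, Guth and Murphy.

For Theorem B we show that every Følner set meets some translate of itself in a small nonempty set. The proof adapts the binary-tree argument of stable regularity [MS, TW]; see also [H].

## 2. Preliminaries

Write $N[F]=F\cup\partial F$. For disjoint sets, $e(F,F')$ is the number of edges between them. We have
$$|\partial F|\le B(F)\le\Delta|\partial F|,$$
and both boundaries are subadditive under unions.

Let $G=\operatorname{Aut}(X)$. A *translate* of $F$ is a set $gF$ with $g\in G$. Any finite set has a translate disjoint from any other given finite set.

For sets with finite boundary,
$$|\partial(F\cup F')|+|\partial(F\cap F')|\le|\partial F|+|\partial F'|,\tag{1}$$
$$B(F\setminus F')+B(F'\setminus F)\le B(F)+B(F'),\tag{2}$$
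$$|\partial(F\setminus N[F'])|+|\partial(F'\setminus N[F])|\le|\partial F|+|\partial F'|.\tag{3}$$
These are standard. Inequality (1) follows from $\mathbf 1_{\partial F}=\mathbf 1_{N[F]}-\mathbf 1_F$, and (2) is checked edge by edge. For (3), use the inclusion
$$\partial(F\setminus N[F'])\subset(\partial F\setminus F')\cup(\partial F'\cap F)$$
and the same inclusion with $F,F'$ exchanged.

With the topology of pointwise convergence, $G$ is locally compact and the vertex stabilizers $G_x$ are compact and open. Let $\mu$ be a left Haar measure. We call $X$ *unimodular* if $G$ is unimodular, or equivalently if $\mu(G_x)$ does not depend on $x$. In that case $\mu$ is also invariant under right translation and inversion, and we normalize $\mu(G_x)=1$. Then $\mu\{g:gx=y\}=1$ for all $x,y$, so for finite $A$ and $F$,
$$\mu\{g:x\in gA\}=|A|,\qquad\int_G|F\cap gA|\,d\mu(g)=|F||A|.\tag{4}$$
For a Cayley graph, the reader may take $G$ to be the group itself, with counting measure.

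For finite $F$, let
$$w(F)=\min_{\text{orderings of }F}\ \max_{\text{initial segments }P}|F\cap\partial P|.$$
For $P\subset F$ we have $\partial P\subset\partial F\cup(F\cap\partial P)$. Hence $F$ has an ordering whose initial segments satisfy
$$|\partial P|\le|\partial F|+w(F).\tag{5}$$
If $F=U\sqcup U'$, listing $U$ before $U'$ gives
$$w(F)\le|U'\cap\partial U|+\max\{w(U),w(U')\}.\tag{6}$$

## 3. Sparse cuts from growth

For a vertex-transitive graph $Y$, let $\beta_Y(r)$ be the size of a ball of radius $r$. A *thickening* of $X$ is a vertex-transitive graph on $V$ that contains $X$ and whose edges join vertices at bounded $X$-distance. It is locally finite and bi-Lipschitz equivalent to $X$. In particular it has the same number of ends, and it has polynomial growth exactly when $X$ does. Put
$$\gamma(r)=\inf\{\beta_Y(r)/\beta_Y(1):Y\text{ is a thickening of }X\}.$$

**Lemma 1.** *If $X$ is not two-ended and $r_i=(3^{i+1}-1)/2$, then $\gamma(r_i)\ge4^i$ for all $i\ge0$.*

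*Proof.* Let $Y$ be a thickening. By transitivity and compactness it contains a bi-infinite geodesic $(y_k)_{k\in\mathbb Z}$. There are vertices arbitrarily far from this geodesic, since otherwise $Y$ would be quasi-isometric to $\mathbb Z$ and hence two-ended.

Given $r$, choose $z$ at distance exactly $2r+1$ from the geodesic. Reindex so that $y_0$ is a nearest point to $z$. The four balls of radius $r$ centred at $y_0$, $y_{2r+1}$, $y_{-2r-1}$ and $z$ are disjoint. They lie in the ball of radius $3r+1$ about $y_0$. Thus $\beta_Y(3r+1)\ge4\beta_Y(r)$. Now use $r_0=1$ and $r_{i+1}=3r_i+1$. ∎

An *$L$-cut* of a finite set $F$ is a partition $F=U\sqcup U'$ into nonempty sets with
$$|U'\cap\partial U|\le L\min\{|U|,|U'|\}.$$

**Lemma 2.** *Let $X$ be unimodular. Let $A$ be finite and nonempty, with $m=|A|$ and $\rho=|\partial A|/m$. Let $r\ge1$ be an integer. Then every finite $F$ with $|F|\ge2$ and $|F|\gamma(r)\ge4m$ has a $4r\rho$-cut.*

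*Proof.* Put $k=|F|$. If $\rho>1/(2r)$, take $U'$ to be a single vertex. So assume $\rho\le1/(2r)$, and define
$$d(x,y)=\frac1m\,\mu\{g:x\in gA,\ y\notin gA\}=1-\frac1m\,\mu\{g:x,y\in gA\}.$$
The first formula gives the triangle inequality and the second gives symmetry. Thus $d$ is a $G$-invariant pseudometric with values in $[0,1]$.

If $x,y$ are adjacent, $x\in gA$ and $y\notin gA$, then $y\in g\partial A$. So (4) gives $d(x,y)\le\rho$ for adjacent vertices. It also gives $\sum_y(1-d(x,y))=m$, whence
$$|\{y:d(x,y)\le1/2\}|\le2m.\tag{7}$$

Let $Y$ be the graph joining distinct $x,y$ when $d(x,y)\le1/(2r)$. It is $G$-invariant and contains $X$. The endpoints of each edge lie in a common translate of $A$. Hence $Y$ is a thickening. By (7) and the triangle inequality, $\beta_Y(r)\le2m$. Therefore
$$\beta_Y(1)\le2m/\gamma(r)\le k/2.$$

So for each $x\in F$, at least $k/2$ points $y\in F$ satisfy $d(x,y)>1/(2r)$. It follows that
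$$\int_G|F\cap gA|\,|F\setminus gA|\,d\mu(g)=m\sum_{x,y\in F}d(x,y)\ge\frac{mk^2}{4r}.$$
Put $f(g)=\min\{|F\cap gA|,|F\setminus gA|\}$. The integrand above is at most $kf(g)$, so $\int f\,d\mu\ge mk/(4r)$. By (4),
$$\int_G|F\cap g\partial A|\,d\mu(g)=k\rho m\le4r\rho\int_Gf\,d\mu.$$
Hence some $g$ has $f(g)>0$ and $|F\cap g\partial A|\le4r\rho f(g)$. Take $U=F\cap gA$ and $U'=F\setminus gA$, and note that $U'\cap\partial U\subset F\cap g\partial A$. ∎

**Proposition 3.** *Let $X$ be unimodular and not two-ended, and let $A,m,\rho$ be as in Lemma 2.*

- *(a) Every $F$ with $2\le|F|\le m$ has a $54\rho(m/|F|)^\alpha$-cut.*
- *(b) $w(A)\le162\,|\partial A|$.*
- *(c) Every $F$ with $|F|\le m$ satisfies $w(F)\le270\,(|F|/m)^{1/5}|\partial A|$.*

*Proof.* Define a nonincreasing function on $(0,m]$ by
$$\lambda(t)=6\cdot3^i\rho\qquad\text{when }4^{1-i}m\le t<4^{2-i}m,\quad i\ge1.$$
Since $4r_i<6\cdot3^i$, Lemmas 1 and 2 show that every $F$ with $2\le|F|\le m$ has a $\lambda(|F|)$-cut. Also $3^{i-2}=(4^{i-2})^\alpha<(m/t)^\alpha$, so
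$$\lambda(t)\le54\rho(m/t)^\alpha.$$
This proves (a).

We show by induction on $k=|F|\le m$ that
$$w(F)\le\int_0^k\lambda(t)\,dt.$$
For $k\le1$ we have $w(F)=0$. Otherwise take a $\lambda(k)$-cut, and let $k'<k$ be the size of its larger part. By (6) and the monotonicity of $\lambda$,
$$w(F)\le\lambda(k)(k-k')+\int_0^{k'}\lambda\le\int_0^k\lambda.$$

For (b), compute
$$\int_0^m\lambda=\sum_{i\ge2}6\cdot3^i\rho\cdot12\cdot4^{-i}m=72\rho m\sum_{i\ge2}(3/4)^i=162\,|\partial A|.$$
For (c), integrate the bound $\lambda(t)\le54\rho(m/t)^{4/5}$. ∎

## 4. Proof of Theorem A

Proposition 3 leaves out nonunimodular graphs and two-ended graphs. We treat these directly.

**Proposition 4.** *If $X$ is not unimodular, every finite $A$ satisfies $B(A)\ge|A|$ and $w(A)\le2|\partial A|$.*

*Proof.* Put $h(x)=-\log\mu(G_x)$. Since $\mu(G_x)=|G_xy|\,\mu(G_x\cap G_y)$, we have
$$h(y)-h(x)=\log\frac{|G_xy|}{|G_yx|}.$$
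This difference is $G$-invariant and $h$ is not constant. So over adjacent pairs it attains a maximum $L>0$, say at $(x_0,y_0)$.

Call the pairs in the $G$-orbit of $(x_0,y_0)$ *arrows*. Every vertex has $p=|G_{x_0}y_0|$ outgoing arrows and $q=|G_{y_0}x_0|$ incoming arrows, and $p=e^Lq>q$. At least $(p-q)|A|$ arrows leave $A$, so $B(A)\ge|A|$.

Let $A_t=\{x\in A:h(x)\ge t\}$. The arrows starting in $A_t$ have at least $p|A_t|/q\ge|A_t|$ distinct heads, all in $A_{t+L}\cup\partial A$. Hence
$$|\{x\in A:t\le h(x)<t+L\}|\le|\partial A|\qquad\text{for every }t.$$
Order $A$ by nondecreasing $h$. If $t$ is the largest height in an initial segment $P$, all vertices of $A\cap\partial P$ have height in $[t,t+L]$. There are at most $2|\partial A|$ such vertices. ∎

**Proposition 5.** *If $X$ is two-ended, every finite $A$ has an ordering whose initial segments satisfy $|\partial P|\le\frac32|\partial A|$.*

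*Proof.* Call $Z\subset V$ a *half* if $Z$ and its complement are infinite and $\partial Z$ is finite. Modulo finite sets there are exactly two halves, which we call left and right. Let $\kappa\ge1$ be the least boundary size of a half, and call a half *tight* if it attains $\kappa$.

For a half $Z$, the set $Z^*=V\setminus N[Z]$ is a half of the opposite type, and $\partial Z^*\subset\partial Z$. So if $Z$ is tight, then $Z^*$ is tight with the same boundary. By transitivity, every vertex therefore lies in the boundary of a tight left half. By (1), the union of two tight left halves is tight.

Let $A\ne\varnothing$. Among the tight left halves not containing $A$, choose $Z$ to maximize $|A\cap N[Z]|$. We claim that $A\subset N[Z]$. If $x\in A\setminus N[Z]$, take a tight left half $Z'$ with $x\in\partial Z'$. Then $Z\cup Z'$ is a tight left half that omits $x$, and its closed neighbourhood contains $N[Z]\cup\{x\}$. This contradicts maximality.

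Thus $T=A\setminus Z$ is a nonempty subset of $\partial Z$. No edge joins $Z$ to $Z^*$, so
$$\partial(Z\cup A)\subset(\partial Z\setminus T)\cup(\partial A\cap Z^*),\qquad
\partial(Z^*\cup A)\subset(\partial Z\setminus T)\cup(\partial A\cap Z).$$
Both $Z\cup A$ and $Z^*\cup A$ are halves, so their boundaries have size at least $\kappa$. Therefore
$$|T|\le|\partial A\cap Z^*|\qquad\text{and}\qquad|T|\le|\partial A\cap Z|.$$
In particular $|T|\le|\partial A|/2$. Moreover $\partial(A\cap Z)\subset T\cup(\partial A\setminus Z^*)$, so $|\partial(A\cap Z)|\le|\partial A|$.

Order the smaller set $A\cap Z$ by induction, and then list $T$. Initial segments inside $A\cap Z$ satisfy the required bound by induction. Every later one has boundary contained in $\partial A\cup T$. ∎

### Proof of Theorem A(1) and A(2)

The orderings come from (5) and Propositions 3(b), 4 and 5. Given $n$, choose $A$ with $|A|\ge n$ and $|\partial A|=I_\uparrow(n)$. Its first $n$ vertices give the bound on $I(n)$. The edge bound follows from $I_E\le\Delta I$ and $I_\uparrow\le I_{E,\uparrow}$. ∎

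### Proof of Theorem A(3)

Put $K=163$ and $a=I_\uparrow(1)$. Part (1) gives $\Delta=I(1)\le Ka$. Give each finite set an ordering from part (1), and fix a reference enumeration of $V$. For $i\ge0$, let $\mathcal A_i$ be the family of nonempty finite sets with $|\partial A|\le2^ia$.

We list the vertices in stages $i=0,1,\dots$. At the start of stage $i$, the set $W$ already listed will satisfy
$$|\partial W|\le i\Delta+(2^i-1)a,\qquad I_\uparrow(n)\ge2^{i-1}a\quad\text{for all }n>|W|.\tag{8}$$
This holds for $i=0$ and $W=\varnothing$.

*Case 1: the members of $\mathcal A_i$ have bounded size.* List the first unlisted vertex of the reference enumeration. Then take a largest member of $\mathcal A_i$, translate it off the listed set, and list it in order. Now (8) holds for $i+1$.

*Case 2: the members of $\mathcal A_i$ have unbounded size.* If $|A|>|\partial A|\,\beta_X(R)$, some point of $A$ is at distance more than $R$ from $\partial A$, so $A$ contains a ball of radius $R$. By transitivity, there are therefore members $C_1\subset C_2\subset\cdots$ of $\mathcal A_i$ that contain $W$ and exhaust $V$. List the unlisted vertices of $C_1$ in order, then those of $C_2$, and so on. This finishes the enumeration. Each set listed along the way is the union of $W$ or some $C_l$ with an initial segment of the next set.

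In either case, every listed set arising during stage $i$ has boundary at most
$$(i+1)\Delta+2^ia+K2^ia\le(2K+1)2^ia.$$
By (8), this is at most $(4K+2)I_\uparrow(n)=654\,I_\uparrow(n)$, where $n$ is the size of the listed set. If Case 2 never occurs, the vertices taken from the reference enumeration ensure that all of $V$ is listed. ∎

## 5. Proof of Theorem B

We first show that a set with small relative boundary can be shrunk by a small proportion without increasing its boundary. We then interpolate between consecutive sets.

### Small nonempty intersections

**Lemma 6.** *Let $0<\varepsilon<1$, and put $\ell=\lfloor4/\varepsilon^2\rfloor+1$ and $\eta_0(\varepsilon)=(\varepsilon/4)^{2^\ell}$. Suppose $X$ is unimodular and $A$ is a nonempty finite set with $|\partial A|\le\eta_0(\varepsilon)|A|$. Then some $g\in G$ satisfies*
$$0<|A\cap gA|<\varepsilon|A|.$$

*Proof.* Suppose not. Put $m=|A|$ and $\nu=\mu/m$, and fix $o\in A$. For finite $F$, write $\widehat F=\{g:go\in F\}$, so that $\nu(\widehat F)=|F|/m$.

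The set $D=\{g:A\cap gA\ne\varnothing\}$ is compact and open. It contains $\widehat A$ and $\widehat A\widehat A^{-1}$. Our supposition and (4) give $\nu(D)\le1/\varepsilon$. The unit vectors $u_g=m^{-1/2}\mathbf 1_{gA}\in\ell^2(V)$ satisfy
$$\langle u_g,u_y\rangle\ge\varepsilon\ \text{ if }y\in gD,\qquad\langle u_g,u_y\rangle=0\ \text{ otherwise}.\tag{9}$$

*Step 1: a large set that no translate of $D$ splits.* Say that $g$ *splits* a nonempty compact open set $\Omega\subset G$ if both $\Omega\cap gD$ and $\Omega\setminus gD$ have $\nu$-measure at least $\frac\varepsilon4\nu(\Omega)^2$.

Starting from $\widehat A$, split each set into these two pieces whenever possible. A set at depth $i$ has measure at least $(\varepsilon/4)^{2^i-1}$. We claim that some set at depth less than $\ell$ cannot be split.

Otherwise we obtain a complete binary tree of depth $\ell$. Choose an element $y$ of each leaf and attach the vector $u_y$ to that leaf. To every other node attach the average $z=(z'+z'')/2$ of the vectors of its two children. Pairing with $u_g$, where $g$ splits the node, and using (9), gives $\|z'-z''\|\ge\varepsilon$. By the parallelogram law,
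$$\tfrac12\big(\|z'\|^2+\|z''\|^2\big)\ge\|z\|^2+\varepsilon^2/4.$$
So the mean squared norm increases by at least $\varepsilon^2/4$ at each level. It equals $1$ at the leaves, which contradicts $\ell>4/\varepsilon^2$.

We thus have a compact open $\Omega\subset\widehat A$ that no element splits, with
$$c:=\nu(\Omega)\ge(\varepsilon/4)^{2^\ell-1}>2\eta_0(\varepsilon).$$
Put $\tau=\varepsilon c^2/4$, and note that $2\tau<c$. By left invariance,
$$\min\{\nu(g\Omega\cap D),\ \nu(g\Omega\setminus D)\}<\tau\qquad\text{for all }g\in G.\tag{10}$$

*Step 2: a compact subgroup with a coset carrying much of $\Omega$.* Put
$$M=\{g:\nu(g\Omega\setminus D)<\tau\},\qquad T=\{t:\nu(\Omega\cap t\Omega)\ge2\tau\}.$$
The set $M$ contains the identity, because $\Omega\subset D$. It lies in the compact set $D\Omega^{-1}$, because $\tau<c$. The set $T$ is a symmetric neighbourhood of the identity.

If $g\in M$ and $t\in T$, then
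$$\nu(gt\Omega\cap D)\ge\nu(gt\Omega\cap g\Omega)-\nu(g\Omega\setminus D)>\tau,$$
so $gt\in M$ by (10). Hence the subgroup $H$ generated by $T$ lies in $M$. It is open, hence closed, hence compact.

The function $t\mapsto\nu(\Omega\cap t\Omega)$ has $\nu$-integral $c^2$ and vanishes outside $\Omega\Omega^{-1}\subset D$. Its integral outside $T$ is at most $2\tau\nu(D)\le c^2/2$. By Fubini's theorem and unimodularity,
$$\frac{c^2}2\le\int_H\nu(\Omega\cap t\Omega)\,d\nu(t)=\int_\Omega\nu(\Omega\cap Hy)\,d\nu(y).$$
So some $y_0$ satisfies $\nu(\widehat A\cap Hy_0)\ge c/2$.

*Step 3: such a coset forces a large boundary.* Since $X$ is connected, the symmetric set $S=\{s\in G:so\in N[\{o\}]\}$ generates $G$. The set $H\widehat A$ is compact and $G$ is not. So there is a sequence $y_i=y_{i-1}s_i$, with $s_i\in S$ for $1\le i\le k$, such that $Hy_k\cap\widehat A=\varnothing$. Take $k$ minimal. Then the cosets $Hy_i$ are distinct.

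We have $\widehat As_i\subset\widehat A\cup\widehat{\partial A}$, so right invariance gives
$$\nu(\widehat A\cap Hy_{i-1})\le\nu(\widehat A\cap Hy_i)+\nu(\widehat{\partial A}\cap Hy_i).$$
Summing over $i$ yields
$$c/2\le\nu(\widehat{\partial A})=|\partial A|/m\le\eta_0(\varepsilon).$$
This contradicts Step 1. ∎

For the rest of this section, $b(F)$ is either $|\partial F|$ or $B(F)$. The next argument is the uncrossing step used for edge atoms in [M1, §3].

**Corollary 7.** *Under the hypotheses of Lemma 6, there is $A'\subsetneq A$ with $b(A')\le b(A)$ and $|A\setminus A'|\le2\varepsilon|A|$.*

*Proof.* Take $g$ from Lemma 6. If $b=B$, then (2) and invariance give
$$B(A\setminus gA)+B(A\setminus g^{-1}A)\le2B(A).$$
For vertex boundary, (3) gives the corresponding inequality for $A\setminus N[gA]$ and $A\setminus N[g^{-1}A]$. In each case take the set with the smaller boundary. It omits at least one vertex of $A$, and at most $|A\cap gA|+|\partial A|\le2\varepsilon|A|$ vertices. ∎

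### Interpolation

**Lemma 8.** *Let $Q\subsetneq Q'$ be finite, and put $R=Q'\setminus Q$ and $F=N[R]$. Then $R$ has an ordering whose initial segments $P$ satisfy*
$$b(Q\cup P)\le\max\{b(Q),b(Q')\}+4\Delta\,w(F).$$

*Proof.* We first find weights $\omega:R\to\mathbb Z$ of total weight $\omega(R)=b(Q')-b(Q)$ such that, for every $J\subset F$ and $P=J\cap R$,
$$b(Q\cup P)\le b(Q)+\omega(P)+2e(J,F\setminus J).\tag{11}$$

For edge boundary, put $\omega(x)=e(\{x\},V\setminus Q')-e(\{x\},Q)$. Then
$$B(Q\cup P)=B(Q)+\omega(P)+e(P,R\setminus P),$$
which gives both requirements.

For vertex boundary, assign to each $z\in N[Q']\setminus N[Q]$ a vertex $\pi(z)\in R$ equal or adjacent to $z$. Put $\omega(x)=|\pi^{-1}(x)|-1$. The total weight is
$$|N[Q']|-|N[Q]|-|R|=|\partial Q'|-|\partial Q|.$$
Suppose $z\in N[P]\setminus N[Q]$ and $\pi(z)\notin P$. Then $z\in F$, and $z$ is within distance one of both $J$ and $F\setminus J$. So $z$ is an endpoint of an edge between these two sets. Hence
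$$|N[Q\cup P]|\le|N[Q]|+|\pi^{-1}(P)|+2e(J,F\setminus J).$$
Subtracting $|Q|+|P|$ gives (11).

Now take an ordering of $F$ attaining $w(F)$, and close it up into a cyclic order. Each initial segment sends at most $\Delta w(F)$ edges to the rest of $F$. Each arc $J$ is a difference of two initial segments, or the complement in $F$ of such a difference. So every arc satisfies $e(J,F\setminus J)\le2\Delta w(F)$.

The numbers $\omega(x)-\omega(R)/|R|$ sum to zero around the induced cyclic order on $R$. Start listing $R$ just after a position where their partial sum is largest. All partial sums from this starting point are nonpositive. Thus every initial segment $P$ has
$$\omega(P)\le\frac{|P|}{|R|}\,\omega(R)\le\max\{0,\omega(R)\}.$$
Each such $P$ equals $J\cap R$ for an arc $J$, so (11) finishes the proof. ∎

### The orderings

Given $\delta>0$, choose $\varepsilon>0$ such that $\sigma=2(\Delta+1)\varepsilon$ satisfies
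$$\sigma\le1,\qquad1080\,\Delta\,\sigma^{1/5}\le\delta.$$
Put $\eta=\varepsilon\eta_0(\varepsilon)$. Let $A$ have size $m\ge1$, with $b(A)\le\eta m$. Then $B(A)\le\Delta\eta m<m$, so $X$ is unimodular by Proposition 4.

We construct a chain $A=A_0\supsetneq A_1\supsetneq\dots\supsetneq A_k=\varnothing$ with
$$b(A_i)\le b(A),\qquad|A_i\setminus A_{i+1}|\le2\varepsilon m.$$
If $0<|A_i|\le\varepsilon m$, put $A_{i+1}=\varnothing$. If $|A_i|>\varepsilon m$, then $|\partial A_i|\le b(A)\le\eta_0(\varepsilon)|A_i|$, and Corollary 7 supplies $A_{i+1}$.

Each set $F_i=N[A_i\setminus A_{i+1}]$ has at most $\sigma m$ vertices. Proposition 3(c), applied with the original set $A$, gives
$$w(F_i)\le270\,\sigma^{1/5}b(A).$$
List the differences $A_{k-1}\setminus A_k,\dots,A_0\setminus A_1$ in turn, using the orderings of Lemma 8. Every initial segment $P$ then satisfies
$$b(P)\le(1+1080\,\Delta\,\sigma^{1/5})\,b(A)\le(1+\delta)\,b(A).$$

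### The limits

Let $I_b$ and $I_{b,\uparrow}$ be the exact and monotone profiles for $b$. Taking disjoint translates shows that $I_b$ is subadditive. By Fekete's lemma,
$$I_b(n)/n\to h:=\inf_nI_b(n)/n.$$

If $h>0$, then $hn\le I_{b,\uparrow}(n)\le I_b(n)=(h+o(1))n$, and the ratio tends to $1$.

If $h=0$, choose $A$ with $|A|\ge n$ and $b(A)=I_{b,\uparrow}(n)$. For large $n$ we have $b(A)/|A|\le I_b(n)/n\le\eta$. The first $n$ vertices in the ordering just constructed show that $I_b(n)\le(1+\delta)I_{b,\uparrow}(n)$. Since $\delta$ was arbitrary, Theorem B follows. ∎

## 6. Proof of Theorem C

We first bound $j$. If $X$ is not unimodular, Proposition 4 gives $j(v)\le1\le\Delta j(u)$, which suffices.

Suppose $X$ is unimodular. Let $A$ attain $j(v)$, and put $m=|A|$ and $\rho=|\partial A|/m$. We may assume $m>u$, since otherwise $j(v)=j(u)$. Consider the following statement, for constants $C,\theta>0$:
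$$\text{every }F\text{ with }2\le|F|\le m\text{ has a }C\rho\,(m/|F|)^\theta\text{-cut}.\tag{12}$$
By Proposition 3(a), it holds with $C=54$ and $\theta=\alpha$.

If $X$ does not have polynomial growth, we use the following consequence of [TT, Corollary 1.4], which extends work of Breuillard, Green and Tao [BGT].

> For every $d>0$ there is an integer $r_*(d)\ge1$ such that a connected, locally finite vertex-transitive graph $Y$ with $\beta_Y(r)\le r^d\beta_Y(1)$ for some integer $r\ge r_*(d)$ has polynomial growth.

Given $\theta\in(0,1)$, put $r_*=r_*(1/\theta)$. No thickening of $X$ has polynomial growth, so $\gamma(r)\ge r^{1/\theta}$ for all $r\ge r_*$. Lemma 2 with $r=\lceil r_*(4m/|F|)^\theta\rceil$ now gives (12) with $C=32r_*$.

Assume (12). Starting from $A$, cut each piece of size greater than $u$ until none remains. A cut $F=U\sqcup U'$ severs at most $\Delta|U'\cap\partial U|$ edges. Charge these equally to the vertices of the smaller part, breaking ties arbitrarily. Each of those vertices receives at most $\Delta C\rho(m/|F|)^\theta$.

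The sizes of the pieces at which a given vertex is charged all exceed $u$, and they at least halve from one charge to the next. So its total charge is at most
$$\frac{\Delta C\rho\,(m/u)^\theta}{1-2^{-\theta}}.$$
The final pieces $F_i$ have size at most $u$. Each severed edge lies in the boundary of two of them, and $\rho m\le B(A)$. Therefore
$$\frac m{j(u)}\le\sum_iB(F_i)\le B(A)\Big(1+\frac{2\Delta C}{1-2^{-\theta}}\Big(\frac mu\Big)^\theta\Big).$$
Since $j(v)=m/B(A)$ and $m\le v$, this gives
$$j(v)\le C'\Delta\Big(\frac vu\Big)^\theta j(u),\qquad C'=1+\frac{2C}{1-2^{-\theta}}.$$
For $C=54$ and $\theta=\alpha$ we have $2^{-\theta}=1/\sqrt3$, and hence $C'<257$.

It remains to bound $I_E(u)$, with no unimodularity assumption. Let $F$ attain $j(u)$. As in [M1], the union of $\lceil u/|F|\rceil$ disjoint translates of $F$ shows that $I_{E,\uparrow}(u)\le2u/j(u)$. Also $1/j(v)\le I_E(v)/v$. By Theorem A,
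$$I_E(u)\le\frac{326\,\Delta u}{j(u)}\le326\,C'\Delta^2\Big(\frac uv\Big)^{1-\theta}I_E(v).$$
Finally, $326\cdot257<10^5$. ∎
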